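\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[total={6in,9in}]{geometry}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\title{Curvature flow with drift on lattices:\\ a sharp threshold and a cascade of pinned directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the continuum limit of the discrete Allen--Cahn equation on $\Z^d$ with a weak driving force. Let $\eps$ be the interface width and $\eps h$ the lattice spacing, with $h \to 0$. We show that interfaces follow the mean curvature flow with drift if $\lim h|\log\eps|<\pi^2$, and that this fails above $\pi^2$. Beyond this threshold the limit is a different geometric flow, for which we prove a comparison principle. Under this flow a point of the interface that is locally extreme in the direction $k\in\Z^d$ cannot advance if $\pi^2|k|<\lim h|\log\eps|$. In the plane a growing disc therefore comes to rest as a rounded square, octagon, $16$-gon, and so on. The thresholds come from an asymptotic formula, which we prove, for the exponentially small pinning region in every rational direction.
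\end{abstract}

\section{Introduction}

The aim of this paper is to identify the geometric law that governs large closed interfaces for the Allen--Cahn lattice differential equation (LDE)
\begin{equation}\label{eq:lde}
\dot u_x=\frac1{h^2}\sum_{i=1}^d\big(u_{x+e_i}+u_{x-e_i}-2u_x\big)+g(u_x;\beta),\qquad x\in\Z^d,
\end{equation}
in any dimension $d\ge2$, with the standard cubic nonlinearity
\[
g(u;\beta)=(2u+\beta)(1-u^2).
\]
For $w=(1+u)/2$ and a rescaled time this is the discrete Nagumo equation with reaction term $8h^2w(w-a)(1-w)$ and $a=\frac12-\frac\beta4$.

Curvature and detuning compete on interfaces of size $1/\beta$. We therefore fix $F>0$, set $\beta=\eps F$, and rescale space by $\delta=\eps h$ and time by $\eps^2$. This gives
\begin{equation}\label{eq:main}
u_t=\Delta_\delta u+\eps^{-2}g(u;\eps F),\qquad x\in\delta\Z^d,
\end{equation}
where $\Delta_\delta$ is the usual finite difference Laplacian. When $\eps$ and $h$ tend to zero, the number of lattice points across the interface tends to infinity. It is then natural to expect that the boundary of the region $\{u\approx1\}$ moves by the mean curvature flow with drift
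\begin{equation}\label{eq:mcf}
V=F-H .
\end{equation}
Here $V$ is the outward normal velocity and $H$ is the sum of the principal curvatures, taken positive for a ball.

Our main results show that the outcome is decided by the number
\begin{equation}\label{eq:lambda}
\lambda=\lim\frac{h|\log\eps|}{\pi^2}.
\end{equation}
The limit is \eqref{eq:mcf} if $\lambda<1$. If $\lambda>1$, then \eqref{eq:mcf} acquires a one-sided constraint for each primitive vector $k\in\Z^d$ with $|k|<\lambda$: local maxima of $k\cdot x$ on the region $\{u\approx1\}$ may recede, but they cannot advance. We prove that this constrained flow is well-posed and that it is the limit of \eqref{eq:main} for all time, through singularities.

\paragraph{Modelling background}
Equation \eqref{eq:lde} is a basic model for phase boundaries in crystals and for invasions in patchy media. Its best known feature is pinning: planar fronts can stand still although $\beta\neq0$ \cite{Keener,MP}. The range of $\beta$ where this happens can jump at rational directions, an effect known as crystallographic pinning \cite{CMV,HMP}. In the form \eqref{eq:main} the equation is also the simplest phase-field scheme for computing \eqref{eq:mcf}, and grid pinning is a familiar hazard of such schemes \cite{MBO}.

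\paragraph{Motivation}
Juki\'c and Hupkes \cite{JH1,JH2} proved that front-like solutions on $\Z^2$ are described for large times by a discretized mean curvature flow with drift, extending the stability theory of \cite{HHV}. They consider nearly planar interfaces in one unpinned rational direction, and they name the expansion of closed interfaces as a long-term goal. A closed interface has every normal direction, including the pinned ones. The question we address is how a curvature flow with drift is affected by these directions.

\paragraph{Curved PDE fronts}
For the continuous Allen--Cahn equation the passage to \eqref{eq:mcf} is classical \cite{BK,Chen,ESS,BSS}. Barles and Souganidis \cite{BS} extended the method to anisotropic and periodic models that have a smooth family of planar waves in all directions. This assumption can fail in periodic media, and Feldman and Morfe \cite{FM} constructed media in which all motion stops. The closest precedent that we know for our limiting flow is due to Cesaroni, Dirr and Novaga \cite{CDN}. They homogenize a heat equation with an oscillating source and find an effective equation that is discontinuous at zero slope.

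\paragraph{Discrete setting}
Chen, Elliott, Gardiner and Zhao \cite{CEGZ} proved that finite differences for the balanced equation converge to mean curvature flow if $\delta=O(\eps^p)$ for some $p>1$. In our notation this is part of the case $\lambda=0$. Transitions between motion and pinning have been analysed for spin and thresholding models \cite{BGN,MY}, in which the relevant quantities are algebraic in the parameters.

For \eqref{eq:lde} the pinning region is exponentially small in $h$. Its width was computed with formal exponential asymptotics by King and Chapman \cite{KC} in one dimension, and by Dean, Matthews, Cox and King \cite{DMCK} for rational directions in the plane. For coordinate directions the stationary equation is an area-preserving map, and separatrix splitting for such maps has a rigorous theory; see \cite{Gel}. From that theory we take the idea of an inner equation near a complex pole. The use of positivity to show that the leading coefficient does not vanish goes back to \cite{Suris,GS}. For general $k$ the map has a higher dimension, so we work with a Fourier truncation instead of invariant manifolds. The same truncation gives exponentially accurate profiles in the directions that are not pinned.

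\paragraph{Pinned curvature flows}
The constraint has a simple interpretation. An interface whose normal is close to $k/|k|$ is a staircase of terraces, and it advances by moving its steps sideways. At a local maximum of $k\cdot x$ a new terrace has to be created, and this is what pinning forbids.

No sufficiently accurate smooth profiles are available in the pinned directions. We replace the usual barriers there by exact solutions, which we control through their energy. The resulting law is discontinuous in the normal, and it assigns a whole interval $[0,F]$ of velocities to a flat piece of interface. The comparison principle therefore needs a nonlocal argument, which we give in \S\ref{sec:comp}.

\paragraph{Outlook}
We do not identify the limit when $\lambda$ equals one of the thresholds $|k|$. For $\lambda=\infty$ we only prove that \eqref{eq:mcf} fails, and we do not treat fixed $h$. We work with the cubic throughout. The constant $\pi^2$ reflects the position of the poles of $\tanh$ and will differ for other nonlinearities.

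\paragraph{Organization}
The main results are stated in \S\ref{sec:main}. We construct approximate profiles in \S\ref{sec:prof} and use them in \S\ref{sec:pin} to compute the pinning regions. In \S\ref{sec:lim} we derive the motion of the limiting phases. The comparison principle is proved in \S\ref{sec:comp}, and \S\ref{sec:conv} completes the proofs.

\section{Main results}\label{sec:main}

A vector $k\in\Z^d$ is primitive if its entries have greatest common divisor one. For a unit vector $n$ we write
\[
[\Delta_n\Phi](\xi)=\frac1{h^2}\sum_{i=1}^d\big(\Phi(\xi+hn_i)+\Phi(\xi-hn_i)-2\Phi(\xi)\big),\qquad
\Lambda_n(p)=\sum_{i=1}^d4\sin^2\frac{n_ip}2 .
\]
The operator $\Delta_n$ has the Fourier symbol $-h^{-2}\Lambda_n(h\omega)$. If $n=k/|k|$ with $k$ primitive, the first positive zero of $\Lambda_n$ is $2\pi|k|$. For all other $n$ there is no positive zero.

\subsection{Pinned fronts}

A \emph{standing front} in the primitive direction $k$ is a sequence $w:\Z\to[-1,1]$ with $w_j\to\pm1$ as $j\to\pm\infty$ for which $u_x=w_{k\cdot x}$ is an equilibrium of \eqref{eq:lde}.

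\begin{thm}[see \S\ref{sec:pin}]\label{thm:pin}
Let $k$ be primitive and let $h$ be sufficiently small. Then there is a number $\beta_k(h)$ such that a standing front in the direction $k$ exists if and only if $|\beta|\le\beta_k(h)$. For some $\gamma_k>0$ we have
\[
\beta_k(h)=\big(\gamma_k+o(1)\big)\,h^{-4}e^{-\pi^2|k|/h},\qquad h\to0 .
\]
\end{thm}

The constant is the fourfold convolution $\gamma_k=3\pi^2|k|\,Y_0^{*4}(2\pi|k|)$. Here $Y_0$ vanishes outside $[0,\pi|k|]$, and on this interval it is the solution $Y\ge1$ of $\Lambda_{k/|k|}Y=2\,Y*Y*Y$ that is constructed in Lemma \ref{lem:inner}.

\subsection{The limiting flow}

Fix $\lambda\in[0,\infty)$ that is not the length of a primitive vector, and introduce the finite set of pinned normals
\[
P=\{k/|k| : k\text{ primitive},\ |k|<\lambda\}.
\]
Consider a closed set $Z\subset\R^d\times[0,\infty)$ with time slices $Z(t)$. A smooth function $\varphi$ \emph{touches} $Z$ at a point $(x_0,t_0)\in Z$ with $t_0>0$ if $\varphi|_Z$ has a local maximum there and $\nabla\varphi\ne0$. At this point we write
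\[
\nu=\frac{\nabla\varphi}{|\nabla\varphi|},\qquad V=-\frac{\varphi_t}{|\nabla\varphi|},\qquad H=\operatorname{div}\frac{\nabla\varphi}{|\nabla\varphi|}.
\]
For $f\in\R$ we call $Z$ \emph{$f$-admissible} if it has the following three properties.
\begin{itemize}
\item[(A0)] If $(x,t)\in Z$ and $t>0$, then $\dist(x,Z(s))\to0$ as $s\uparrow t$.
\item[(A1)] If $\varphi$ touches $Z$ with $\nu\notin P$, then $V\le f-H$.
\item[(A2)] If a function $\varphi=\nu\cdot x-a(t)$ with $\nu\in P$ touches $Z$, then $V\le\max\{f,0\}$.
\end{itemize}
A \emph{$(-)$-flow} is a $(-F)$-admissible set. A \emph{$(+)$-flow} is an $F$-admissible set that is bounded on bounded time intervals and obeys the following constraint.
\begin{itemize}
\item[(A3)] Let $\nu\in P$, let $O\subset\R^d$ be bounded and open, and let $0<t_1<t_2$. If $Z$ meets $\overline O\times[t_1,t_2]$, then the maximum of $\nu\cdot x$ over this intersection is attained at a point with $x\in\partial O$ or $t=t_1$.
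\end{itemize}
These two types of set describe the phases $u\approx-1$ and $u\approx1$.

\begin{proposition}[see \S\ref{sec:comp}]\label{prop:comp}
A $(+)$-flow and a $(-)$-flow that are disjoint at $t=0$ are disjoint for all $t\ge0$.
\end{proposition}

Now let $\psi_0\in C(\R^d)$ satisfy $\psi_0(x)\to-\infty$ as $|x|\to\infty$, and define
\begin{align*}
\psi^+(x,t)&=\sup\{c:(x,t)\text{ lies in a $(+)$-flow $Z$ with }Z(0)\subset\{\psi_0\ge c\}\},\\
\psi^-(x,t)&=\inf\{c:(x,t)\text{ lies in a $(-)$-flow $Z$ with }Z(0)\subset\{\psi_0\le c\}\}.
\end{align*}

\begin{thm}[see \S\ref{sec:conv}]\label{thm:flow}
We have $\psi^+=\psi^-$. This common function $\psi$ is real-valued and continuous, with $\psi(\cdot,0)=\psi_0$.
\end{thm}

For $\lambda<1$ the set $P$ is empty. The superlevel and sublevel sets of the usual level set solution of \eqref{eq:mcf} \cite{CGG,BSS} are then $(+)$-flows and $(-)$-flows, so $\psi$ is that solution.

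\subsection{Interface asymptotics}

We consider solutions $u^\eps$ of \eqref{eq:main} along a sequence $\eps\to0$, under two assumptions.
\begin{itemize}
\item[(H$\lambda$)] We have $h=h(\eps)\to0$. The limit \eqref{eq:lambda} exists, is finite and is not the length of a primitive vector.
\item[(H0)] The initial conditions take values in $[-1,1]$. On each compact subset of $\{\pm\psi_0>0\}$ the functions $\pm u^\eps(\cdot,0)$ have a positive lower bound that is uniform for small $\eps$.
\end{itemize}

\begin{thm}[see \S\ref{sec:conv}]\label{thm:conv}
Assume (H$\lambda$) and (H0). Then $u^\eps\to\pm1$ locally uniformly on $\{\pm\psi>0\}\cap\{t>0\}$.
\end{thm}

The first consequence is the sharp condition on the mesh.

\begin{cor}[see \S\ref{sec:conv}]\label{cor:sharp}
Assume (H0) and let $h\to0$. If $\limsup h|\log\eps|<\pi^2$, then the conclusion of Theorem \ref{thm:conv} holds with the level set solution of \eqref{eq:mcf}. If $\liminf h|\log\eps|>\pi^2$, then $u^\eps\to-1$ for all $t>0$ outside any closed coordinate box that contains $\{\psi_0\ge0\}$. In that case \eqref{eq:mcf} is not the limit for any initial ball of radius larger than $(d-1)/F$.
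\end{cor}

The second consequence describes where a disc comes to rest.

\begin{cor}[see \S\ref{sec:conv}]\label{cor:poly}
Let $d=2$, $\lambda>1$ and $\psi_0=R-|x|$ with $R>1/F$. Let $\Omega_R$ be the union of all closed discs of radius $1/F$ that lie in the polygon $\Pi_R=\{x:\nu\cdot x\le R\text{ for all }\nu\in P\}$. Then $\psi(\cdot,t)<0$ outside $\Omega_R$ for all $t$, while $\psi(\cdot,t)>0$ on any compact subset of the interior of $\Omega_R$ for all large $t$.
\end{cor}

The polygon $\Pi_R$ is a square for $1<\lambda<\sqrt2$, an octagon for $\sqrt2<\lambda<\sqrt5$ and a $16$-gon for $\sqrt5<\lambda<\sqrt{10}$.

\section{Approximate profiles}\label{sec:prof}

The function $\tanh$ solves $\Phi''+g(\Phi;0)=0$. Here we correct it so that the lattice equation holds exactly for all frequencies up to $p_1/h$. We write $\hat v(\omega)=\int ve^{-i\omega\xi}d\xi$ and let $X_b$ be the space with squared norm $\int(1+\omega^2)e^{2b|\omega|}|\hat v|^2d\omega$. Its elements are holomorphic in the strip $|\mathrm{Im}\,\xi|<b$, and the norm is equivalent to the sum of the $H^1$-norms on the two boundary lines. Hence $X_b$ is an algebra, and multiplication by $\tanh$ is bounded on it if $b<\pi/2$.

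\begin{proposition}\label{prop:prof}
Fix $p_1>0$ and $0<b<\pi/2$. Let $\mathcal N$ be a closed spherical cap such that $\Lambda_n>0$ on $(0,p_1]$ for all $n\in\mathcal N$. For small $h$ there are odd real functions $\Phi(\cdot,n)=\tanh+v$ with the following properties, uniformly for $n\in\mathcal N$.
\begin{enumerate}[(i)]
\item The function $v$ and its first two derivatives with respect to $n$ are $O(h^2)$ in $X_b$.
\item The residual $\mathcal R=\Delta_n\Phi+g(\Phi;0)$ satisfies $\|\mathcal R\|_{H^2}\le Ce^{-bp_1/h}$.
\item We have $|\Phi|\le1+\|\mathcal R\|_\infty$, and $|1-\Phi(\xi)|\le Ce^{-\xi}+\|\mathcal R\|_\infty$ for $\xi\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\mathcal R=S[v]-(4-\Delta_n)v$, where
\begin{equation}\label{eq:S}
S[v]=(\Delta_n-\partial_\xi^2)\tanh+\,6v\sech^2-\,6v^2\tanh-\,2v^3 .
\end{equation}
Let $T_h$ be the Fourier multiplier with symbol $\mathbf 1_{|h\omega|\le p_1}/(4+h^{-2}\Lambda_n(h\omega))$. We will solve $v=T_hS[v]$, which gives
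\begin{equation}\label{eq:R}
\widehat{\mathcal R}=\mathbf 1_{|h\omega|>p_1}\widehat{S[v]} .
\end{equation}

We have $0\le p^2-\Lambda_n(p)\le p^4/12$, and the derivatives of $\Lambda_n$ along the sphere are $O(p^4)$ on $[0,p_1]$. On this interval we also have $\Lambda_n\ge cp^2$. Write $T_0=(4-\partial_\xi^2)^{-1}$ and fix $b'\in(b,\pi/2)$. Then $T_h-T_0$ is $O(h^2)$ as an operator on $X_{b'}$, together with its $n$-derivatives. The first term in \eqref{eq:S} and its $n$-derivatives are $O(h^2)$ in $X_{b'}$.

The operator $v\mapsto T_0(v\sech^2)$ is compact on $X_{b'}$. The $L^2$-kernel of $\partial_\xi^2-4+6\sech^2$ is spanned by the even function $\sech^2$. Therefore $I-6T_0\sech^2$ is invertible on the odd real functions in $X_{b'}$. The contraction principle now yields a solution that satisfies (i), and (ii) follows from \eqref{eq:R}.

At a maximum of $\Phi$ above one we have $-4(\Phi-1)\ge g(\Phi;0)\ge\mathcal R$, which gives the first bound in (iii). For $\xi\ge2$ the function $w=1-\Phi$ satisfies $\Delta_nw-c(\xi)w=-\mathcal R$ with $c\ge3$, and it tends to zero at infinity. Since $\Delta_ne^{-\xi}\le2e^{-\xi}$, the second bound follows from the maximum principle.
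\end{proof}

\section{Pinning regions}\label{sec:pin}

In this section we prove Theorem \ref{thm:pin}. We fix a primitive vector $k$ and write $n=k/|k|$, $\Lambda=\Lambda_n$, $p_*=2\pi|k|$ and $\omega_*=p_*/h$. We apply Proposition \ref{prop:prof} with $p_1=\frac34p_*$ and $b=\frac32$. The pinning force turns out to be a single Fourier coefficient of $\mathcal R\Phi'$, which the following result evaluates.

\begin{proposition}\label{prop:coef}
As $h\to0$ we have
\[
\int_\R\mathcal R\,\Phi'e^{-i\omega_*\xi}\,d\xi=-2\pi i\,\big(C_k+o(1)\big)h^{-4}e^{-\pi^2|k|/h},\qquad C_k=\tfrac12p_*Y_0^{*4}(p_*)>0 .
\]
\end{proposition}

\subsection{Bounds near the pole}

Let $\|\cdot\|_\tau$ be the $L^2$-norm on the line $\mathrm{Im}\,\xi=-\frac\pi2+\tau$, so that $2\pi\|w\|_\tau^2=\int e^{(\pi-2\tau)\omega}|\hat w|^2d\omega$. We set $\tau_0=1/5$.

\begin{lemma}\label{lem:pole}
There are constants $M$ and $K$ so that for small $h$ and $Kh\le\tau\le2\tau_0$ we have
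\[
\|v\|_\tau\le Mh^2\tau^{-5/2},\qquad\|S[v]\|_\tau\le Ch^2\tau^{-9/2}.
\]
\end{lemma}

\begin{proof}
The function $1/\Lambda(p)-1/p^2$ is bounded on $(0,p_1]$, so the symbol of $T_h$ is at most $\min\{\frac14,\omega^{-2}+Ch^2\}$. For $\omega\ge1$ we have $\omega^{-2}\le\int_0^{\tau_0}se^{-s\omega}ds+2e^{-\tau_0\omega}$. For $\omega\le1$ and $0<\tau\le\tau_0$ we have $e^{-\tau\omega}\le Ce^{-\tau_0\omega}$. Minkowski's inequality hence gives
\begin{equation}\label{eq:T}
\|T_hw\|_\tau\le\int_0^{\tau_0}s\|w\|_{\tau+s}\,ds+Ch^2\|w\|_\tau+C\|w\|_{\tau_0},\qquad0<\tau\le\tau_0 .
\end{equation}

On $[\tau_0,2\tau_0]$ both $\|v\|_\tau$ and $\|S[v]\|_\tau$ are $O(h^2)$ by Proposition \ref{prop:prof}. Since $\hat v$ has compact support, $\|v\|_\tau$ is continuous in $\tau$. It suffices to show that if the bound for $v$ holds on $[\tau,2\tau_0]$, with $Kh\le\tau\le\tau_0$, then it holds strictly at $\tau$.

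Let $\tau'\in[\tau,2\tau_0]$. On the corresponding line we have $|\tanh|\le1/\sin\tau'$ and $6|\sech|^2\le6/\sin^2\tau'\le6.5/\tau'^2$. The support of $\hat v$ and the Cauchy--Schwarz inequality give
\[
|v|\le Ch^{-1/2}\|v\|_{\tau'}\le CMK^{-3/2}/\tau'
\]
there. The transform of the first term in \eqref{eq:S} is bounded by $Ch^2\omega^4/|\sinh(\pi\omega/2)|$. If $K$ is large in terms of $M$, we obtain
\[
\|S[v]\|_{\tau'}\le(C+7M)h^2\tau'^{-9/2}
\]
with $C$ independent of $M$. Now $\int_0^\infty s(\tau+s)^{-9/2}ds=\frac4{35}\tau^{-5/2}$, so \eqref{eq:T} yields
\[
\|v\|_\tau\le\Big[(C+7M)\big(\tfrac4{35}+CK^{-2}\big)+C\Big]h^2\tau^{-5/2}\le\big(\tfrac9{10}M+C'\big)h^2\tau^{-5/2}.
\]
We conclude by choosing first $M>10C'$ and then $K$.
\end{proof}

\subsection{The inner equation}

We now write $\xi=-\frac{i\pi}2+hz$ and let $|\cdot|_\kappa$ be the $L^2$-norm on the line $\mathrm{Im}\,z=\kappa$. The functions $v_h=hv$ and $S_h=h^3S[v]$ of the variable $z$ satisfy
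\begin{equation}\label{eq:resc}
|v_h|_\kappa\le M\kappa^{-5/2},\qquad|S_h|_\kappa\le C\kappa^{-9/2},\qquad K\le\kappa\le2\tau_0/h .
\end{equation}
In this variable $v_h$ is obtained from $S_h$ by the multiplier $\mathbf 1_{|p|\le p_1}/(\Lambda(p)+4h^2)$. We also have $h\tanh\xi=h\coth(hz)$, which tends to $1/z$.

To describe the limit we use the transform $[\mathcal Ly](z)=-i\int_0^\infty y(p)e^{ipz}dp$. It satisfies $\mathcal L1=1/z$ and $\mathcal Ly_1\,\mathcal Ly_2\,\mathcal Ly_3=-\mathcal L(y_1*y_2*y_3)$, with convolutions taken on $(0,\infty)$. For $w=\mathcal Ly$ we set
\begin{equation}\label{eq:Sinf}
\begin{aligned}
S_0[w]&=\mathcal L(p^2-\Lambda)-6z^{-2}w-6z^{-1}w^2-2w^3\\
&=\mathcal L\big(p^2-\Lambda+6\cdot1*1*y+6\cdot1*y*y+2y^{*3}\big)=\mathcal L\big(2(1+y)^{*3}-\Lambda\big).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:inner}
There is a function $y\ge0$ in $L^2(0,p_1)$, extended by zero, such that $Y=1+y$ satisfies $\Lambda Y=2Y^{*3}$ on $(0,p_1)$. For a suitable choice of $M$ and $K$, the function $v_0=\mathcal Ly$ satisfies $|v_h-v_0|_K\to0$ and $|S_h-S_0[v_0]|_K\to0$.
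\end{lemma}

\begin{proof}
Let $T$ be the multiplier $\mathbf 1_{(0,p_1]}/\Lambda$. As in \eqref{eq:T} we have $|Tw|_\kappa\le\int_0^\infty s|w|_{\kappa+s}ds+C|w|_\kappa$. Consider the functions $w=\mathcal Ly$ with $y\in L^2(0,p_1)$ and $\sup_{\kappa\ge K}\kappa^{5/2}|w|_\kappa\le M$. For large $K$ any two of them satisfy
\[
|S_0[w]-S_0[\tilde w]|_\kappa\le7\kappa^{-2}|w-\tilde w|_\kappa .
\]
We increase $M$ and then $K$ if needed. The computation in Lemma \ref{lem:pole} shows that $TS_0$ maps this ball into itself and contracts it by the factor $\frac9{10}$. Since $p^2\ge\Lambda$, it preserves the condition $y\ge0$ by \eqref{eq:Sinf}. Its fixed point $v_0$ provides the desired $y$.

Set $\mu(\kappa)=\limsup_{h\to0}|v_h-v_0|_\kappa\le2M\kappa^{-5/2}$. On each line $h\coth(hz)$ and $h^2/\sinh^2(hz)$ converge uniformly to $z^{-1}$ and $z^{-2}$. The inhomogeneous term in $S_h$ equals
\[
-i\int_\R\frac{p^2-\Lambda(p)}{1-e^{-\pi p/h}}\,e^{ipz}\,dp,
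\]
which converges to $\mathcal L(p^2-\Lambda)$ in $L^2$. Hence $\limsup|S_h-S_0[v_0]|_\kappa\le7\kappa^{-2}\mu(\kappa)$.

By dominated convergence, the multiplier $\mathbf 1_{|p|\le p_1}/(\Lambda+4h^2)$ applied to $S_0[v_0]$ tends to $v_0$. We apply the rescaled form of \eqref{eq:T} to $S_h-S_0[v_0]$. Its last term is $Ch^{-2}|S_h-S_0[v_0]|_{\tau_0/h}=O(h^{5/2})$. The bounds \eqref{eq:resc} allow us to use Fatou's lemma, and we find
\[
\mu(\kappa)\le\int_0^\infty\frac{7s\,\mu(\kappa+s)}{(\kappa+s)^2}\,ds+\frac{7C\mu(\kappa)}{\kappa^2}.
\]
Thus $\sup\kappa^{5/2}\mu\le\frac9{10}\sup\kappa^{5/2}\mu$, so $\mu=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coef}]
We move the contour to the line $\mathrm{Im}\,z=K$, where $e^{-i\omega_*\xi}=e^{-\pi^2|k|/h}e^{-ip_*z}$. The functions $v_h$ have their spectrum in $[-p_1,p_1]$, so their derivatives converge as well. By \eqref{eq:R} and Lemma \ref{lem:inner} we have
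\[
h^3\mathcal R\to\mathcal L(2Y^{*3}-\Lambda Y),\qquad h^2\Phi'\to\int_0^\infty pY(p)e^{ipz}dp
\]
in $L^2$ on this line. Plancherel's theorem gives the stated asymptotics with
\[
C_k=\int_0^{p_*}\big(2Y^{*3}-\Lambda Y\big)(p)\,(p_*-p)Y(p_*-p)\,dp=\frac{p_*}2\Big[Y^{*4}-(\Lambda Y)*Y\Big](p_*).
\]
In the second step we symmetrized and used $\Lambda(p_*-p)=\Lambda(p)$.

Now split $Y=Y_0+Y_1$ with $Y_0=Y\mathbf 1_{[0,p_*/2]}$. Terms with two factors $Y_1$ vanish at $p_*$. At this point we hence have $Y^{*4}=Y_0^{*4}+4Y_0^{*3}*Y_1$ and $(\Lambda Y)*Y=2(\Lambda Y_0)*Y_1=4Y_0^{*3}*Y_1$. This leaves $C_k=\frac12p_*Y_0^{*4}(p_*)$, which is positive because $Y\ge1$.
\end{proof}

\subsection{Standing fronts}

For $s\in\R$ the operator $\Delta_n$ acts on functions on the grid $s+\frac h{|k|}\Z$. We equip these with the inner product $\langle w,\tilde w\rangle=\frac h{|k|}\sum w\tilde w$ and write $L=\Delta_n+g_u(\Phi;0)$. The next lemma uses the compactness method of \cite{BCC}.

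\begin{lemma}\label{lem:border}
For small $h$ the map $(w,\beta)\mapsto\big(Lw+\beta(1-\Phi^2),\langle w,\Phi'\rangle\big)$ is invertible on $\ell^2\times\R$. Its inverse is bounded uniformly in $h$ and $s$.
\end{lemma}

\begin{proof}
The map is a compact perturbation of an invertible one, so a uniform lower bound suffices. Suppose that $\|w\|+|\beta|=1$ while the images tend to zero along a sequence $h\to0$. Since $\Lambda(p)\ge cp^2$ for $|p|\le p_*/2$, the piecewise linear interpolants of $w$ are bounded in $H^1$. Along a subsequence they converge weakly and locally uniformly, and $\beta$ converges. The limits satisfy
\[
w''+(6\sech^2-4)w+\beta\sech^2=0,\qquad\textstyle\int w\sech^2=0 .
\]
Testing with $\sech^2$ shows that the limit of $\beta$ is zero, and hence so is that of $w$. But then $(4-\Delta_n)w=6w\sech^2+o(1)\to0$ in $\ell^2$, so $\|w\|\to0$. This is a contradiction.
\end{proof}

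\begin{proof}[Proof of Theorem \ref{thm:pin}]
Write $\varrho=e^{-bp_1/h}=e^{-9\omega_*/8}$. The restrictions of $\mathcal R$ and $\mathcal R'$ to the grid are $O(\varrho)$ in $\ell^2$, and $\|w\|_\infty\le Ch^{-1/2}\|w\|$. Lemma \ref{lem:border} and the contraction principle give a locally unique solution of
\[
\Delta_n(\Phi+w)+g(\Phi+w;\beta)=0,\qquad\langle w,\Phi'\rangle=0,
\]
with $\|w\|+|\beta|\le C\varrho$. We denote it by $\beta(s)$ and $w^s_j=(\Phi+w)(s+jh/|k|)$. Both are continuous in $s$. Increasing $s$ by $h/|k|$ shifts $w^s$ by one site and preserves $\beta(s)$. The maximum principle gives $|w^s|\le1$, so $w^s$ is a standing front.

We pair the equation with $\Phi'$ and use $L\Phi'=\mathcal R'$ and $\int\sech^4=\frac43$. This yields
\[
\big(\tfrac43+o(1)\big)\beta(s)=-\langle\mathcal R,\Phi'\rangle+O(\varrho^2).
\]
Poisson summation gives $\langle\mathcal R,\Phi'\rangle=\sum_l\widehat{\mathcal R\Phi'}(l\omega_*)e^{il\omega_*s}$. The term $l=0$ vanishes by parity. The terms with $|l|\ge2$ contribute $O(e^{-3\omega_*})$, since $\mathcal R$ and $\Phi'$ are bounded in $L^2$ on the lines $\mathrm{Im}\,\xi=\pm b$. Both errors are exponentially smaller than $e^{-\pi\omega_*/2}$. Proposition \ref{prop:coef} therefore shows that
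\[
\beta(s)=-3\pi C_k\,h^{-4}e^{-\pi^2|k|/h}\big(\sin(\omega_*s)+o(1)\big).
\]
Set $\beta_k=\max_s\beta(s)$. Every value in $[0,\beta_k]$ is attained. In view of the symmetry $(w_j,\beta)\mapsto(-w_{-j},-\beta)$, it remains to exclude a standing front $\bar w$ with $\beta>\beta_k$.

Such a front has $|\bar w|<1$ by the strong maximum principle. It is hence a strict supersolution for each parameter $\beta(s)$. Choose a finite interval $J$ with $\bar w\le-0.9$ at and beyond its left end and $\bar w\ge0.9$ at and beyond its right end. Since $w^s\to\pm1$ on $J$ as $s\to\pm\infty$, there is an $s$ with $\min_J(\bar w-w^s)=0$.

The front $w^s$ is uniformly close to an increasing sequence, so $w^s\le-0.8$ to the left of $J$. At a negative minimum of $\bar w-w^s$ both values would thus lie in $[-1,-0.8]$ or both in $[0.9,1]$. This is impossible because $g(\cdot\,;\beta(s))$ decreases there. Hence $\bar w\ge w^s$ everywhere, with equality at some site. At that site $\bar w$ cannot be a strict supersolution.
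\end{proof}

The proof of Proposition \ref{prop:prof}(iii) also applies to the fronts $w^s$. They approach $\pm1$ at the rate $Ce^{-|\xi|}$, uniformly in $h$.

\section{Motion of the limiting phases}\label{sec:lim}

In this section $h\to0$ and we write $\ell=|\log\eps|^2$ and $t_*=\eps^2\ell$. We define $Z^\pm$ as the set of all limits, along subsequences, of points $(x_\eps,t_\eps)$ with
\[
t_\eps\ge t_*,\qquad\pm u^\eps(x_\eps,t_\eps)\ge-1+\eps^2 .
\]
These sets are closed and cover $\R^d\times[0,\infty)$. On a compact subset of $\{t>0\}$ that misses $Z^\pm$ we have $\pm u^\eps<-1+\eps^2$ for all small $\eps$.

\begin{proposition}\label{prop:lim}
Assume (H$\lambda$) and (H0). Then $Z^\pm$ is a $(\pm)$-flow with $Z^\pm(0)\subset\{\pm\psi_0\ge0\}$. Moreover, $Z^\pm(t)$ lies within distance $C(1+t)$ of $\{\pm\psi_0\ge0\}$, where $C$ depends only on $d$ and $F$.
\end{proposition}

The function $-u^\eps$ solves \eqref{eq:main} with $-F$ in place of $F$. To treat both phases at once, we let $(u,Z,f)$ stand for $(u^\eps,Z^+,F)$ or $(-u^\eps,Z^-,-F)$, and we call $f$ the force.

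\subsection{Preliminaries}

\begin{lemma}\label{lem:bulk}
Let $U$ solve \eqref{eq:main} with a fixed force and with values in $[-1,1]$. The following statements hold for small $\eps$.
\begin{enumerate}[(i)]
\item Suppose that $U\le-\frac12$ on $D\times[t_1,t_0]$, where $D=\{|x-x_0|_\infty\le\eps\ell\}$. Then
\[
1+U(x_0,t_0)\le e^{-(t_0-t_1)/\eps^2}\sup_D\big(1+U(\cdot,t_1)\big)+\eps^3 .
\]
In particular, $U(x_0,t_0)<-1+\eps^2$ if $t_0-t_1\ge t_*$.
\item Fix $\eta,r>0$. If $U(\cdot,0)\le-\eta$ on $B_{2r}(x_0)$, then $U<-1+\eps^2$ on $B_r(x_0)\times[t_*,2t_*]$.
\item If the force of $U$ exceeds $f$, then $U+\eps^2$ is a supersolution for the force $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $-1\le U\le-\frac12$ we have $g\le-(1+U)$. Item (i) follows by comparing $1+U$ with the first term of the stated bound plus $\sum_i\cosh\big((x-x_0)_i/2\eps\big)/\cosh\big((\ell-1)/2\big)$.

For (ii), let $\bar U(t)$ be the spatially constant solution that starts at $-\eta$. It satisfies $1+\bar U\le C_\eta e^{-t/\eps^2}$. For a lattice point $x_1\in B_r(x_0)$, the Lipschitz bound on $g$ and the comparison principle give
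\[
U-\bar U\le e^{Ct/\eps^2-cr/\eps}\sum_i\cosh\big((x-x_1)_i/\eps\big).
\]
We evaluate this at $x=x_1$.

For (iii), let $f'>f$ be the force of $U$. We need $g(U;\eps f')\ge g(U+\eps^2;\eps f)$. For $|U|\ge0.8$ this holds because $g$ decreases. For $|U|\le0.8$ it holds because $\eps(f'-f)(1-U^2)\gg\eps^2$.
\end{proof}

We also need energy estimates in the style of \cite{BK}. Let $\nabla_\delta$ be the forward difference gradient and put $E=E_1+E_2$, with
\[
E_1=\frac\eps2\int|\nabla_\delta U|^2,\qquad E_2=\frac1{2\eps}\int(1-U^2)^2 .
\]
The integral is either the lattice sum with weight $\delta^d$, or the Lebesgue integral over a period cell when \eqref{eq:main} is posed for all $x\in\R^d$. The latter equation decouples over the translates of the lattice. It obeys the comparison principle and is invariant under all translations.

We write $G(U)=\int_{-1}^U(1-s^2)\,ds$ and $\sigma=G(1)=\frac43$. For a solution with force $f'$ and finite energy we introduce
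\[
\mathcal D(t)=\eps\int_0^t\!\!\int U_t^2,\qquad\mathcal M(t)=\int_0^t\!\!\int|\partial_tG(U)| .
\]
The identity $E'=-\eps\int U_t^2+f'\int\partial_tG(U)$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:en}
E(t)+\tfrac12\mathcal D(t)\le e^{f'^2t}E(0),\qquad
E(t)+\mathcal D(t)\le E(0)+|f'|\mathcal M(t),\qquad
\mathcal M(t)^2\le\mathcal D(t)\int_0^t2E_2 .
\end{equation}

\begin{lemma}\label{lem:clear}
There is a constant $c_0=c_0(d,F)>0$ so that the following holds for each $r\in(0,1]$ and all small $\eps$. If $u(\cdot,t_1)\le-1+\eps^2$ on $B_{2r}(x_0)$, then $u<-1+\eps^2$ on $B_{c_0r}(x_0)\times[t_1+t_*,t_1+c_0r^2]$.
\end{lemma}

\begin{proof}
We move the lattice point nearest to $x_0$ to the origin and take $t_1=0$. Let $U\ge u$ be the lattice solution with force $f$ and initial value $\min\{1,\tanh((|x|-r)/\eps)+\eps^2\}$. Then $E(0)\le Cr^{d-1}$, so \eqref{eq:en} gives $\mathcal M(t)\le Cr^{d-1}\sqrt t$ for $t\le1$.

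By symmetry and the maximum principle for first differences, $U$ is even in each $x_i$ and nondecreasing in $|x_i|$. Suppose that $U(x,t)>-\frac12$ at some point with $|x|_\infty\le r/(8d)$. Then $U(\cdot,t)>-\frac12$ on the cube $[r/(8d),r/(4d)]^d$, where $U(\cdot,0)$ is close to $-1$. Hence $\mathcal M(t)\ge cr^d$, which is impossible for $t\le c_0r^2$ if $c_0$ is small. Lemma \ref{lem:bulk}(i) completes the proof.
\end{proof}

\subsection{Unpinned normals}

The barrier below is the classical one from \cite{Chen,BSS,BS}, with $\tanh$ replaced by the profile from \S\ref{sec:prof}.

\begin{lemma}\label{lem:A1}
Assume (H$\lambda$). Then $Z$ satisfies (A1).
\end{lemma}

\begin{proof}
Suppose that $\varphi$ touches $Z$ at $(x_0,t_0)$ with $\nu\notin P$ and $V+H>f$. Subtracting $|x-x_0|^4+(t-t_0)^2$ makes the maximum strict. Let $\rho(\cdot,t)$ be the signed distance to the level set $\{\varphi(\cdot,t)=\varphi(x_0,t_0)\}$, taken positive on the side of $Z$. At the touching point we have $\nabla\rho=-\nu$ and $\rho_t-\Delta\rho=V+H$.

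Since $-\nu\notin P$ and $\lambda$ is not a threshold, there is a number $p_1>2\pi\lambda$ and a cap $\mathcal N$ around $-\nu$ to which Proposition \ref{prop:prof} applies. We choose $b$ with $bp_1>\pi^2\lambda$. Then $\|\mathcal R\|_\infty=o(\eps)$.

Pick a small closed cylinder $\mathcal C$ centred at $(x_0,t_0)$ and constants $\alpha,\eta>0$ so that $\nabla\rho\in\mathcal N$ and $\rho_t-\Delta\rho\ge f+6\eta$ on $\mathcal C$, while $\rho\ge3\alpha$ on $Z\cap\partial\mathcal C$. We define
\[
\bar u=\Phi(\xi,\nabla\rho)+\eta\eps,\qquad\xi=(\rho-\alpha)/\eps .
\]
At the points $x\pm\delta e_i$ the two arguments of $\Phi$ are
\[
\xi\pm h\rho_{x_i}+\tfrac12\eps h^2\rho_{x_ix_i}+O(\eps^2h^3),\qquad\nabla\rho\pm\eps h\nabla\rho_{x_i}+O(\eps^2h^2).
\]
We expand around $(\xi\pm h\rho_{x_i},\nabla\rho)$. The two terms that are linear in $\pm\eps h\nabla\rho_{x_i}$ together contribute $O(\eps\|\partial_\xi\partial_n\Phi\|_\infty)$ to $\eps^2\Delta_\delta\bar u$. By Proposition \ref{prop:prof}(i) we thus have, with $n=\nabla\rho$ and uniformly on $\mathcal C$,
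\begin{align*}
\eps^2\Delta_\delta\bar u&=\Delta_n\Phi+\eps\Delta\rho\,\sech^2\xi+o(\eps),\\
\eps^2\bar u_t&=\eps\rho_t\sech^2\xi+o(\eps),\\
g(\bar u;\eps f)&=g(\Phi;0)+\eps f\sech^2\xi+\eta\eps(6\sech^2\xi-4)+o(\eps).
\end{align*}
Consequently
\[
\eps^2(\bar u_t-\Delta_\delta\bar u)-g(\bar u;\eps f)\ge4\eta\eps-\mathcal R+o(\eps)>0 .
\]

Near $\partial\mathcal C$ we have $u<-1+\eps^2$ or $\rho\ge2\alpha$. In both cases $u\le\bar u$ by Proposition \ref{prop:prof}(iii). Hence $u\le\bar u$ on $\mathcal C$, and so $u\le-\frac12$ on a fixed neighbourhood of $(x_0,t_0)$. Lemma \ref{lem:bulk}(i) now gives $(x_0,t_0)\notin Z$, a contradiction.
\end{proof}

\subsection{Pinned normals}

We first show that a flat interface cannot outrun the drift. The barrier is an exact solution whose interface is flat, apart from a periodic grid of low ridges. The energy bounds its mean displacement, and the ridges protect it from the side.

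\begin{lemma}\label{lem:A2}
The set $Z$ satisfies (A2).
\end{lemma}

\begin{proof}
Suppose not. After decreasing $V$ slightly, we have $(x_0,t_0)\in Z$ and $\nu\cdot(x-x_0)\le V(t-t_0)$ at all nearby points of $Z$ with $t\le t_0$, where $V>\max\{f,0\}$. We choose constants
\[
\max\{f,0\}<f'<V'<V,\qquad0<2\eta<V,\qquad(1-\eta)V'>f' .
\]
We use coordinates $x=(y,\zeta)$ with $\zeta=\nu\cdot x$. Let $Q$ be a small cube of side $r$ in $\nu^\perp$. Pick a smooth $Q$-periodic function $\chi$ with values in $[0,1]$ that equals one near $\partial Q$ and vanishes on a set $Q'\subset Q$ with $|Q'|\ge(1-\eta)|Q|$. For small $\tau>0$, let $U$ and $U^0$ solve \eqref{eq:main} on $\R^d\times[0,\tau]$ with the forces $f'$ and $0$ and the common initial value
\[
\tanh\big((2V\tau\chi(y)-\zeta)/\eps\big).
\]
The constants below do not depend on $\tau$ or $\eps$. We take $\eps$ small in terms of $\tau$, and in particular $h\le\tau^2$.

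\emph{Step 1: mean displacement.} We integrate over $Q\times\R$. Telescoping and Taylor's formula give
\[
\sigma|Q|=-\int\nu\cdot\nabla_\delta G(U)\le\int(1-U^2)|\nabla_\delta U|+C\delta\int|\nabla_\delta U|^2\le2\sqrt{E_1E_2}+ChE .
\]
We also have $E(0)\le\sigma|Q|+C\tau^2$. With \eqref{eq:en} this shows that $\sigma|Q|-C\tau^2\le E(t)\le\sigma|Q|+C\tau$ and $(\sqrt{E_1}-\sqrt{E_2})^2\le C\tau$. Hence $2E_2\le\sigma|Q|+C\sqrt\tau$ and $\mathcal D(\tau)\le C\tau^2+f'\mathcal M(\tau)$. The last inequality in \eqref{eq:en} now gives
\begin{equation}\label{eq:disp}
\mathcal M(\tau)\le\sigma|Q|f'\tau+C\tau^{3/2}.
\end{equation}
For $U^0$ the same argument gives the bound $C\tau^{3/2}$.

\emph{Step 2: the ridges persist.} By the comparison principle, $U$ and $U^0$ are nonincreasing under translation by any vector $(y',\zeta')$ with $\zeta'\ge2V\tau\|\nabla\chi\|_\infty|y'|$. Suppose that $U^0<\frac12$ at some point with $\zeta\le2V\tau\chi(y)-\eta\tau$. Using the translations with $\zeta'\le\eta\tau/4$, we find that $U^0<\frac12$ on a set of volume at least $c\tau$ on which the initial value is close to one. For small $\tau$ this contradicts Step 1. Since $U\ge U^0$, we can apply Lemma \ref{lem:bulk}(i) to $-U$ with $t_1=0$ and obtain
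\begin{equation}\label{eq:ridge}
U+\eps^2\ge1\qquad\text{for }\zeta\le2V\tau\chi(y)-2\eta\tau,\quad0\le t\le\tau .
\end{equation}

\emph{Step 3: some point lags behind.} Suppose that $U(y,V'\tau,\tau)>-0.6$ for all $y\in Q'$, along a subsequence. By monotonicity the same bound holds on $Q'\times[0,V'\tau]$. As $E_2$ is bounded, $U(\cdot,\tau)\to1$ in measure on this set, while $U(\cdot,0)\to-1$. Hence $\liminf\mathcal M(\tau)\ge\sigma(1-\eta)|Q|V'\tau$, which contradicts \eqref{eq:disp} for small $\tau$. We fix such a $\tau$. For small $\eps$ there is then a point $y_\eps\in Q'$ with $U(y_\eps,V'\tau,\tau)\le-0.6$.

\emph{Step 4: comparison.} By Lemma \ref{lem:bulk}(i) there are points $(x_\eps,t_\eps)\to(x_0,t_0)$, along a subsequence, at which $u>-\frac12$. We translate $u$ so that $(x_\eps,t_\eps)$ moves to $(y_\eps,V'\tau,\tau)$. If $r$ and $\tau$ were chosen small enough, then on $Q\times[-r,r]\times[0,\tau]$ we have $u<-1+\eps^2$, except possibly where
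\[
\zeta\le V'\tau+V(t-\tau)+o(1).
\]
At $t=0$ these exceptional points have $\zeta\le-(V-V')\tau+o(1)$, so $U+\eps^2\ge1$ there. Near the spatial boundary they are covered by \eqref{eq:ridge}. Lemma \ref{lem:bulk}(iii) and the comparison principle give $u\le U+\eps^2$ throughout. At $(y_\eps,V'\tau,\tau)$ this is a contradiction.
\end{proof}

\begin{lemma}\label{lem:A3}
Let $k$ be primitive with $\pi^2|k|<\liminf h|\log\eps|$. Then $Z^+$ satisfies (A3) for $\nu=k/|k|$.
\end{lemma}

\begin{proof}
Otherwise there are $a\in\R$ and $\alpha>0$ such that $\nu\cdot x<a-\alpha$ at all points of $Z^+$ on the parabolic boundary of $O\times[t_1,t_2]$, while $\nu\cdot x>a+\alpha$ at some point of $Z^+$ in $O\times(t_1,t_2]$. Since $Z^+$ is closed, we can increase $t_2$ slightly and assume that this point is interior.

By Theorem \ref{thm:pin} we have $\beta_k(h)/\eps\to\infty$. One of the fronts $w^s$ from \S\ref{sec:pin} hence has $\beta(s)=2\eps F$. After a reflection and a lattice translation it gives an equilibrium $U$ of \eqref{eq:main} with force $2F$, such that $U+\eps^2\ge1$ for $\nu\cdot x\le a-\alpha$ and $U+\eps^2\le-\frac12$ for $\nu\cdot x\ge a+\alpha$. By Lemma \ref{lem:bulk}(iii) we have $u^\eps\le U+\eps^2$ on $O\times[t_1,t_2]$. Lemma \ref{lem:bulk}(i) then excludes the interior point from $Z^+$.
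\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lim}]
Let $r\in(0,1]$. By Lemma \ref{lem:clear}, the set $Z^\pm(t)$ lies within distance $2r$ of $Z^\pm(s)$ whenever $0<s<t<s+c_0r^2$. Combining this lemma with Lemma \ref{lem:bulk}(ii), we see that $Z^\pm(t)$ lies within distance $4r$ of $\{\pm\psi_0\ge0\}$ for $0\le t<c_0r^2$. This gives (A0), the initial inclusion and the growth bound, without any use of (H$\lambda$). The other properties were established in Lemmas \ref{lem:A1}--\ref{lem:A3}.
\end{proof}

\section{The comparison principle}\label{sec:comp}

Here we prove Proposition \ref{prop:comp}. The usual doubling of variables shows that a closest approach can only occur with a pinned normal. A shifting argument, familiar from singular curvature flows \cite{OS,GG}, then shows that both sets are touched by planes. This is not yet a contradiction. The remaining step is to show that the plane which touches the $(+)$-flow carries an isolated summit, so that (A3) applies. It rests on the following strong maximum principle.

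\begin{lemma}\label{lem:hopf}
Let $Z$ be $f$-admissible. Suppose that $\varphi=\nu\cdot x-a(t)$, with $|\nu|=1$, touches $Z$ at $(x_0,t_0)$ and that $a'(t_0)>f$. Then $Z(t_0)$ contains a neighbourhood of $x_0$ in the hyperplane $x_0+\nu^\perp$.
\end{lemma}

\begin{proof}
We normalize $\varphi(x_0,t_0)=0$ and write $w^\perp$ for the projection of $w$ onto $\nu^\perp$. Suppose that $x_1\in x_0+\nu^\perp$ does not lie in $Z(t_0)$, and that $r=|x_1-x_0|$ is so small that $\varphi\le0$ on the part of $Z$ in the region
\[
|(x-x_1)^\perp|\le2r,\qquad|\nu\cdot(x-x_0)|\le r,\qquad|t-t_0|\le r .
\]
Over this part of $Z$ we maximize
\[
\varphi_\kappa=\varphi+\kappa\big(r^2-|(x-x_1)^\perp|^2\big)-\sqrt\kappa\,(t-t_0)^2 .
\]
The maximum is nonnegative. At a maximum point we therefore have $|(x-x_1)^\perp|\le r$, $|t-t_0|\le r\kappa^{1/4}$ and $|\varphi|\le\kappa r^2$. For small $\kappa$ this point is interior, so $\varphi_\kappa$ touches $Z$ there. Moreover $(x-x_1)^\perp\ne0$, because $Z$ misses a neighbourhood of $(x_1,t_0)$.

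The normal of $\varphi_\kappa$ thus differs from $\nu$ but tends to $\nu$. It is hence not in the finite set $P$. Applying (A1) and letting $\kappa\to0$ gives $a'(t_0)\le f$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comp}]
Let $Z^+$ and $Z^-$ now denote the two given flows, and suppose that they meet.

\emph{Step 1: a closest approach.} The function $D(t)=\dist(Z^+(t),Z^-(t))$ is lower semicontinuous. Pick $0<r<D(0)/3$ and let $t_1>0$ be the first time with $D(t_1)\le r$. By (A0) we have $D(t)\to r$ as $t\uparrow t_1$. Choose $t'<t_1$ with $D(t')<\frac32r$ and $\eta>0$ with $\eta/(t_1-t')<r/4$. For $c\in\R^d$ with $|c|<r/4$, let $m(c)$ be the minimum of
\[
\Psi=|y-x-c|+\Theta(t,s),\qquad\Theta(t,s)=\frac{(t-s)^2}{2\alpha}+\frac\eta{t_1-t},
\]
over all $(x,t)\in Z^+$ and $(y,s)\in Z^-$ with $t<t_1$. Then $m(c)\le2r$.

As $\alpha\to0$, the minimizers stay in a compact set with $t$ bounded away from $t_1$, and $t-s\to0$. Any limit point has $|y-x|\ge r$, and it has $t>0$ because $D(0)>3r$. We can hence fix $\alpha$ so that for every $c$ all minimizers have $t,s>0$ and $y-x\ne c$. To each minimizer we attach the normal $\nu=(y-x-c)/|y-x-c|$ and the velocities $V^+=\Theta_t$ and $V^-=\Theta_s$. Note that
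\begin{equation}\label{eq:sum}
V^++V^-=\eta/(t_1-t)^2>0 .
\end{equation}

\emph{Step 2: the normal is pinned.} We apply the theorem on sums \cite[Thm.~3.2]{CIL} to the zero functions on the locally compact sets $Z^\pm$, whose sum minus $\Psi$ has a maximum. It provides symmetric matrices $X^\pm$ so that $(D_{(x,t)}\Psi,X^+)$ and $(D_{(y,s)}\Psi,X^-)$ lie in the closed superjets of these functions, with $\mathrm{diag}(X^+,X^-)\le D^2\Psi+(D^2\Psi)^2$. Since $\Psi$ is invariant under simultaneous translation of $x$ and $y$, the spatial block of $X^++X^-$ is nonpositive.

Suppose that $\nu\notin P$. As $P$ is finite and symmetric, (A1) passes to these closed jets. It gives $V^\pm\le\pm F+\mathrm{tr}_{\nu^\perp}X^\pm$. Adding the two inequalities contradicts \eqref{eq:sum}. Every minimizer therefore has $\nu\in P$.

\emph{Step 3: both sets are touched by planes.} The function $m$ is Lipschitz. At a point of differentiability every minimizer has $\nu=-\nabla m$. Fix such a point $c$ and a minimizer $(x_0,t_0,y_0,s_0)$, and set $w_0=y_0-x_0$. By compactness and the finiteness of $P$, the minimizers for all $c'$ near $c$ have this same normal $\nu$. Hence $m(c')=m(c)-\nu\cdot(c'-c)$ near $c$.

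We use this with $c'=c+(y-x-w_0)^\perp$. For all $(x,t)\in Z^+$ and $(y,s)\in Z^-$ with $t<t_1$ and $y-x$ close to $w_0$ we obtain
\begin{equation}\label{eq:flat}
\nu\cdot(y-x-w_0)+\Theta(t,s)-\Theta(t_0,s_0)\ge0 .
\end{equation}
Consider the compact set
\[
\Sigma=\{x\in Z^+(t_0):x+w_0\in Z^-(s_0),\ \nu\cdot x=\nu\cdot x_0\},
\]
which contains $x_0$. Let $\bar x\in\Sigma$. Fixing $(y,s)=(\bar x+w_0,s_0)$ in \eqref{eq:flat} gives
\begin{equation}\label{eq:plane}
\nu\cdot(x-x_0)\le\Theta(t,s_0)-\Theta(t_0,s_0)\qquad\text{on }Z^+\text{ near }(\bar x,t_0).
\end{equation}
So $Z^+$ is touched there by a plane with normal $\nu$ and velocity $V^+$. In the same way $Z^-$ is touched at $(\bar x+w_0,s_0)$ by a plane with normal $-\nu$ and velocity $V^-$. Property (A2) gives $V^+\le F$ and $V^-\le0$. Together with \eqref{eq:sum} this implies
\[
V^+>0,\qquad V^->-F .
\]

\emph{Step 4: an isolated summit.} Since $V^->-F$, Lemma \ref{lem:hopf} applies to $Z^-$ at each point $(\bar x+w_0,s_0)$. It shows that every $x\in Z^+(t_0)$ near $\bar x$ with $\nu\cdot x=\nu\cdot x_0$ belongs to $\Sigma$. By compactness there is a bounded open set $O\supset\Sigma$ so that this statement holds on all of $\overline O$, and so that \eqref{eq:plane} holds for $x\in\overline O$ and $t$ near $t_0$.

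In particular $\nu\cdot x<\nu\cdot x_0$ on $Z^+(t_0)\cap\partial O$. As $Z^+$ is closed, this persists for $t\in[t_0-\tau,t_0]$ if $\tau$ is small. Since $V^+>0$, the same strict inequality holds on $Z^+(t_0-\tau)\cap\overline O$ by \eqref{eq:plane}. But $(x_0,t_0)\in Z^+$ and $x_0\in O$, which contradicts (A3).
\end{proof}

\section{Convergence and limiting shapes}\label{sec:conv}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Proposition \ref{prop:comp} gives $\psi^+\le\psi^-$. Choose any sequence that satisfies (H$\lambda$) with the given $\lambda$. For $c\in\R$, let $Z_c^\pm$ be the flows that Proposition \ref{prop:lim} associates to the initial condition $\tanh(\psi_0-c)$. Every point lies in $Z_c^+$ or in $Z_c^-$, so it satisfies $\psi^+\ge c$ or $\psi^-\le c$. As $c$ is arbitrary, we have $\psi^+=\psi^-$.

By the growth bound in Proposition \ref{prop:lim}, a given point misses $Z_c^+$ for large $c$ and misses $Z_c^-$ for very negative $c$. Hence $\psi$ is finite. The initial inclusions give $\psi(\cdot,0)=\psi_0$ in the same way. Finally, the sets
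\[
\{\psi\ge c\}=\bigcap_{c'<c}Z_{c'}^+,\qquad\{\psi\le c\}=\bigcap_{c'>c}Z_{c'}^-
\]
are closed, so $\psi$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Proposition \ref{prop:lim} and the definition of $\psi^\pm$ show that $Z^+\subset\{\psi\ge0\}$ and $Z^-\subset\{\psi\le0\}$. On a compact subset of $\{\pm\psi>0\}\cap\{t>0\}$ we therefore have $\pm u^\eps>1-\eps^2$ for small $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
In the first case every subsequence has a further subsequence that satisfies (H$\lambda$) with $\lambda<1$, and Theorem \ref{thm:conv} applies with $P=\emptyset$.

In the second case $Z^+$ still starts in $\{\psi_0\ge0\}$ and is bounded on bounded time intervals. We apply Lemma \ref{lem:A3} with $k=\pm e_i$, a large ball $O$ and $t_1\downarrow0$. This confines $Z^+$ to the box. Under \eqref{eq:mcf}, on the other hand, a ball of radius larger than $(d-1)/F$ grows without bound.
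\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
Let $c>0$ be small. The boundary of $\Omega_{R+c}$ consists of segments with normals in $P$ and of circular arcs of radius $1/F$. Consider the closure of its complement as a stationary set. Every function that touches this set has $V=0$, and it has $H\le-F$ if $\nu\notin P$. The set is hence a $(-)$-flow. It lies in $\{\psi_0\le-c\}$, so $\psi\le-c$ on it for all time. Letting $c\to0$ gives the first claim.

Now let $x$ be an interior point of $\Omega_R$. We can pick $c>0$ and $r\in(1/F,R-c)$, together with a closed disc $\overline B_r(z)$ that contains $x$ in its interior and lies in the interior of $\Pi_{R-c}$. Let $z(t)$ move smoothly along the segment from $0$ to $z$ with speed at most $F-1/r$, and then stop. Let $Z(t)$ be the convex hull of $\overline B_{R-c}(0)$ and $\overline B_r(z(t))$.

This set is a union of discs of fixed radii at least $r$, whose centres move with speed at most $F-1/r$. Properties (A0)--(A2) follow. For $\nu\in P$ the only local maximum of the height in the direction $\nu$ on $Z(t)$ is the stationary point $(R-c)\nu$, so (A3) holds as well. Thus $Z$ is a $(+)$-flow that starts in $\{\psi_0\ge c\}$, and $\psi\ge c$ on $\overline B_r(z)$ for all large $t$. The second claim follows by compactness.
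\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BSS} G. Barles, H. M. Soner and P. E. Souganidis (1993), Front propagation and phase field theory. \emph{SIAM J. Control Optim.} 31.
\bibitem{BS} G. Barles and P. E. Souganidis (1998), A new approach to front propagation problems: theory and applications. \emph{Arch. Ration. Mech. Anal.} 141.
\bibitem{BCC} P. W. Bates, X. Chen and A. Chmaj (2003), Traveling waves of bistable dynamics on a lattice. \emph{SIAM J. Math. Anal.} 35.
\bibitem{BGN} A. Braides, M. S. Gelli and M. Novaga (2010), Motion and pinning of discrete interfaces. \emph{Arch. Ration. Mech. Anal.} 195.
\bibitem{BK} L. Bronsard and R. V. Kohn (1991), Motion by mean curvature as the singular limit of Ginzburg--Landau dynamics. \emph{J. Differential Equations} 90.
\bibitem{CMV} J. W. Cahn, J. Mallet-Paret and E. S. Van Vleck (1998), Traveling wave solutions for systems of ODEs on a two-dimensional spatial lattice. \emph{SIAM J. Appl. Math.} 59.
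\bibitem{CDN} A. Cesaroni, N. Dirr and M. Novaga (2017), Homogenization of a semilinear heat equation. \emph{J. \'Ec. polytech. Math.} 4.
\bibitem{Chen} X. Chen (1992), Generation and propagation of interfaces for reaction-diffusion equations. \emph{J. Differential Equations} 96.
\bibitem{CEGZ} X. Chen, C. M. Elliott, A. Gardiner and J. J. Zhao (1998), Convergence of numerical solutions to the Allen--Cahn equation. \emph{Appl. Anal.} 69.
\bibitem{CGG} Y.-G. Chen, Y. Giga and S. Goto (1991), Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations. \emph{J. Differential Geom.} 33.
\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions (1992), User's guide to viscosity solutions of second order partial differential equations. \emph{Bull. Amer. Math. Soc.} 27.
\bibitem{DMCK} A. D. Dean, P. C. Matthews, S. M. Cox and J. R. King (2015), Orientation-dependent pinning and homoclinic snaking on a planar lattice. \emph{SIAM J. Appl. Dyn. Syst.} 14.
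\bibitem{FM} W. M. Feldman and P. S. Morfe (2021), The occurrence of surface tension gradient discontinuities and zero mobility for Allen--Cahn and curvature flows in periodic media. arXiv:2108.00558.
\bibitem{Gel} V. G. Gelfreich (1999), A proof of the exponentially small transversality of the separatrices for the standard map. \emph{Comm. Math. Phys.} 201.
\bibitem{GS} V. Gelfreich and D. Sauzin (2001), Borel summation and splitting of separatrices for the H\'enon map. \emph{Ann. Inst. Fourier} 51.
\bibitem{GG} M.-H. Giga and Y. Giga (1998), Evolving graphs by singular weighted curvature. \emph{Arch. Ration. Mech. Anal.} 141.
\bibitem{ESS} L. C. Evans, H. M. Soner and P. E. Souganidis (1992), Phase transitions and generalized motion by mean curvature. \emph{Comm. Pure Appl. Math.} 45.
\bibitem{HHV} A. Hoffman, H. J. Hupkes and E. S. Van Vleck (2015), Multi-dimensional stability of waves travelling through rectangular lattices in rational directions. \emph{Trans. Amer. Math. Soc.} 367.
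\bibitem{HMP} A. Hoffman and J. Mallet-Paret (2010), Universality of crystallographic pinning. \emph{J. Dynam. Differential Equations} 22.
\bibitem{JH1} M. Juki\'c and H. J. Hupkes (2019), Dynamics of curved travelling fronts for the discrete Allen--Cahn equation on a two-dimensional lattice. arXiv:1911.03273.
\bibitem{JH2} M. Juki\'c and H. J. Hupkes (2021), Curvature-driven front propagation through planar lattices in oblique directions. arXiv:2107.04418.
\bibitem{Keener} J. P. Keener (1987), Propagation and its failure in coupled systems of discrete excitable cells. \emph{SIAM J. Appl. Math.} 47.
\bibitem{KC} J. R. King and S. J. Chapman (2001), Asymptotics beyond all orders and Stokes lines in nonlinear differential-difference equations. \emph{European J. Appl. Math.} 12.
\bibitem{MP} J. Mallet-Paret (1999), The global structure of traveling waves in spatially discrete dynamical systems. \emph{J. Dynam. Differential Equations} 11.
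\bibitem{MBO} B. Merriman, J. K. Bence and S. J. Osher (1994), Motion of multiple junctions: a level set approach. \emph{J. Comput. Phys.} 112.
\bibitem{MY} O. Misiats and N. K. Yip (2014), Convergence of space-time discrete threshold dynamics to anisotropic motion by mean curvature. arXiv:1411.0301.
\bibitem{OS} M. Ohnuma and M.-H. Sato (1993), Singular degenerate parabolic equations with applications to geometric evolutions. \emph{Differential Integral Equations} 6.
\bibitem{Suris} Yu. B. Suris (1994), On the complex separatrices of some standard-like maps. \emph{Nonlinearity} 7.
\end{thebibliography}

\end{document}
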